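\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\SSi}{\operatorname{SS}^\infty}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ol}{\overline}

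\begin{document}

\title[$C^0$-Rigidity in Arbitrary Contact Manifolds]{$C^0$-Rigidity of Coisotropics, Characteristic Foliations and Loose Legendrians in Arbitrary Contact Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a homeomorphism of contact manifolds which is locally a uniform limit of contact embeddings sends a coisotropic submanifold to a coisotropic submanifold whenever the image is of class $C^1$. When the image is smooth, the characteristic foliation is preserved, including its singular points and singular leaves. Nothing is assumed about the ambient manifolds or the conformal factors. We also prove the conjecture of Asano--Ike--Kuo--Li that contact homeomorphisms preserve looseness, and we prove their conjecture on the Gauss map of a closed Legendrian at the level of homotopy groups, hence in full for spheres. The main ingredients are a displacement argument for non-negative Legendrian isotopies, Murphy's $h$-principle, and twisted generating functions.
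\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context and background}
This paper studies what a $C^0$-limit of contactomorphisms can do to Legendrian and coisotropic submanifolds, in an arbitrary contact manifold and without control of the conformal factors.

By the theorem of Gromov and Eliashberg, a diffeomorphism that is a uniform limit of symplectomorphisms is symplectic. Humili\`ere--Leclercq--Seyfaddini \cite{HLS} proved a version for submanifolds: if a symplectic homeomorphism maps a coisotropic onto a smooth submanifold, then the image is coisotropic and the characteristic foliations correspond. Their theorem is local and holds in every symplectic manifold.

The Gromov--Eliashberg theorem also holds for contactomorphisms \cite{MS}, but the contact version of \cite{HLS} has been known only in part. If $\varphi_k^*\alpha=e^{h_k}\alpha$, uniform convergence of the $\varphi_k$ gives no bound on the conformal factors $h_k$, so the lifts to the symplectization need not converge. Rosen--Zhang \cite{RZ} proved that smooth images of coisotropics are coisotropic when the $h_k$ converge uniformly, and Usher \cite{Usher} proved it under local lower bounds on the $h_k$. Dimitroglou Rizell--Sullivan \cite{DRSknot,DRS} removed these hypotheses for properly embedded Legendrians and contactomorphisms supported in a fixed compact set. Asano--Ike--Kuo--Li \cite{AIKL} treated all coisotropics by sheaf quantization, but only for globally defined contactomorphisms of a cosphere bundle. Serraille--Stoki\'c \cite{SS} showed that the characteristic foliation of a surface in a contact $3$-manifold is preserved. We know of no corresponding result on foliations in higher dimensions.

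\subsection{Main results and applications}
Throughout, $(Y,\xi)$ and $(Y',\xi')$ are co-oriented contact manifolds of dimension $2n+1\ge3$. Submanifolds are embedded and without boundary, and they are smooth unless we say otherwise. We call a homeomorphism $\varphi\colon Y\to Y'$ a \emph{contact homeomorphism} if, on every relatively compact open set, it is a uniform limit of contact embeddings into $Y'$. We call it a \emph{local contact homeomorphism} if this holds on some neighborhood of each point. Both classes contain the contact homeomorphisms of the papers above.

For a submanifold $C\subseteq Y$, let $\cD_y$ be the symplectic orthogonal of $T_yC\cap\xi_y$ in $\xi_y$. Then $C$ is \emph{coisotropic} if $\cD_y\subseteq T_yC$ for all $y\in C$. A point is \emph{singular} if $T_yC\subseteq\xi_y$ and \emph{regular} otherwise. For a coisotropic of codimension $\kappa$, the distribution $\cD$ integrates to the \emph{characteristic foliation}. Its leaves have dimension $\kappa$ at regular points and $\kappa-1$ at singular points.

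Our main result is the full contact analogue of \cite{HLS}.

\begin{theorem}\label{thm:main}
Let $\varphi\colon Y\to Y'$ be a local contact homeomorphism, let $C\subseteq Y$ be a coisotropic submanifold, not necessarily properly embedded, and put $C'=\varphi(C)$.
\begin{enumerate}
\item If $C'$ is a $C^1$-submanifold, then it is coisotropic.
\item If $C'$ is smooth, then $\varphi$ maps regular points to regular points, singular points to singular points, and every leaf of the characteristic foliation of $C$ onto a leaf of that of $C'$.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (1) contains \cite[Theorem 1.1]{AIKL} and \cite[Theorem A]{DRS}. For surfaces in $3$-manifolds, part (2) is the theorem of \cite{SS}. Like \cite[Theorem 1.1]{AIKL}, part (1) contradicts the example of a flexible Legendrian disk announced in the preprint \cite{Stokic24}. Our proof is independent of \cite{AIKL} and uses no sheaves.
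\end{remark}

Near a regular point, the local leaf space of a coisotropic is a contact manifold. We obtain the following extension of the contact Gromov--Eliashberg theorem, which is the case $C=Y$.

\begin{corollary}\label{cor:reduction}
In the situation of Theorem \ref{thm:main}(2), $\varphi$ induces near every regular point a homeomorphism of local leaf spaces. If this map is a $C^1$-diffeomorphism, then it preserves the contact structures.
\end{corollary}

Our second result concerns looseness in the sense of Murphy \cite{Murphy}. A Legendrian is \emph{loose} if each component has a loose chart disjoint from the other components.

\begin{theorem}\label{thm:loose}
Let $n\ge2$, let $\varphi\colon Y\to Y'$ be a contact homeomorphism, and let $\Lambda\subseteq Y$ be a properly embedded Legendrian such that $\varphi(\Lambda)$ is smooth. Then $\Lambda$ is loose if and only if $\varphi(\Lambda)$ is loose.
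\end{theorem}

\begin{remark}
This proves \cite[Conjecture 1.10]{AIKL}, which was stated for cosphere bundles, and answers a question in \cite[Section 2.1]{DRS}. The earlier results in this direction, \cite[Theorem 2.1]{DRS} and \cite[Theorem 1.7]{AIKL}, apply when non-looseness is detected by augmentations or sheaves.
\end{remark}

Our last result concerns the stable Lagrangian Gauss map. Write $J\colon U/O\to B\Pic(\bS)=B(\bZ\times BG)$ for the delooped $J$-homomorphism.

\begin{theorem}\label{thm:gauss}
Let $\varphi\colon Y\to Y'$ be a contact homeomorphism and $\Lambda\subseteq Y$ a closed connected Legendrian such that $\Lambda'=\varphi(\Lambda)$ is smooth. Let $\varphi_k$ be contact embeddings converging uniformly to $\varphi$ near $\Lambda$. For large $k$, regard $\varphi_k(\Lambda)$ as a Legendrian in a standard neighborhood of $\Lambda'$, and so in $J^1\Lambda'$. Then its Gauss map $g\colon\varphi_k(\Lambda)\to U/O$ vanishes on all homotopy groups, and $J\circ g$ is null-homotopic.
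\end{theorem}

\begin{corollary}\label{cor:gauss}
Suppose in addition that $Y=Y'$, that the $\varphi_k$ lie in $\operatorname{Cont}_0(Y,\xi)$, and that Gauss maps are defined by a fixed Lagrangian subbundle of $\xi$. Then $g_\Lambda$ and $g_{\Lambda'}\circ\varphi$ agree on homotopy groups and become homotopic after composing with $J$. They are homotopic if $\Lambda$ is a homotopy sphere or if $\dim\Lambda\le4$.
\end{corollary}

\begin{remark}
For cosphere bundles, the assertion about $J$ is \cite[Theorem 1.4]{AIKL}, where $\Lambda$ need not be closed. The assertion about homotopy groups is new even there. Conjecture 1.6 of \cite{AIKL} predicts that $g_\Lambda\simeq g_{\Lambda'}\circ\varphi$ for every $\Lambda$. We do not prove this in general. The constraints in Theorem \ref{thm:gauss} are those that \cite{ACGK} obtain for nearby Lagrangians.
\end{remark}

We now describe the proofs. For Theorem \ref{thm:main} we follow the outline of Usher \cite{Usher}: show that small Hamiltonians cannot push the image of a Legendrian off one of its points, and then use the Legendrians contained in $C$. Conjugation by $\varphi_k$ multiplies Hamiltonians by $e^{-h_k}$ and so destroys bounds on their size. It does preserve inequalities between Hamiltonians, and it preserves the $C^0$-smallness of flows. We therefore replace the energy estimate by a displacement argument in the order defined by non-negative isotopies. Non-negative isotopies were used earlier in this subject by Stoki\'c \cite{Stokic22} and in \cite{DRS}, through the absence of positive loops of closed Legendrians. Our argument takes place in one Darboux chart and gives enough control to recover the leaves. The singular points are handled with invariant manifolds of a Liouville vector field.

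The other two theorems start from the observation in \cite[Theorem 2.1]{DRS} that $\varphi_k(\Lambda)$ and $\varphi(\Lambda)$ each lie in a standard neighborhood of the other. For Theorem \ref{thm:loose} we stabilize one of them at a point far from the loose chart of the other. For Theorem \ref{thm:gauss} the difficulty, noted in \cite{AIKL}, is that $\varphi_k(\Lambda)$ may have short Reeb chords, so that the double used by Guillermou \cite{Gui} and in \cite{ACGK} cannot be pulled apart by the Reeb flow. We separate it after adding a circle to the base.

\section{Non-negative Isotopies and \texorpdfstring{$C^0$}{C0}-Legendrians}

In this section we prove Theorem \ref{thm:involutive}, which says that images of Legendrians under local contact homeomorphisms are involutive.

Given a contact form $\alpha$ with Reeb field $R$, the contact vector field of a function $H$ is defined by $\alpha(X_H)=H$ and $d\alpha(X_H,\cdot)=dH(R)\alpha-dH$. We write $\phi_H^t$ for its flow. It satisfies
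\begin{equation}\label{eq:H}
dH(X_H)=dH(R)\,H.
\end{equation}
One-jet spaces have coordinates $(x,p,z)$ and contact form $dz-p\,dx$.

\subsection{Contact homeomorphisms}

\begin{lemma}\label{lem:inverse}
Let $\varphi_k\colon U\to Y'$ be open embeddings converging uniformly on compact sets to an open embedding $\varphi$. Then every compact set $K\subseteq\varphi(U)$ lies in $\varphi_k(U)$ for large $k$, and $\varphi_k^{-1}\to\varphi^{-1}$ uniformly on $K$.
\end{lemma}
\begin{proof}
Let $y\in K$ and let $D\subseteq U$ be a small closed ball around $\varphi^{-1}(y)$. There is a neighborhood $W$ of $y$ such that, for large $k$, the maps $\varphi_k|_{\partial D}$ and $\varphi|_{\partial D}$ are homotopic in the complement of $W$ inside a chart. Both then have degree $\pm1$ around each point of $W$, so $W\subseteq\varphi_k(D)\cap\varphi(D)$. The balls $D$ can be arbitrarily small, and finitely many sets $W$ cover $K$.
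\end{proof}

Hence contact homeomorphisms, and local contact homeomorphisms, are closed under inversion and composition.

\begin{definition}
A subset $Z$ of a contact manifold is a \emph{$C^0$-Legendrian} if each of its points has a neighborhood in which $Z$ is the image of a smooth Legendrian under a local contact homeomorphism.
\end{definition}

This class is preserved by local contact homeomorphisms. It contains all Legendrian submanifolds of class $C^1$. Indeed, in a suitable Darboux chart such a submanifold is the $1$-jet of a function $w$. It is therefore the image of the zero section under $(x,p,z)\mapsto(x,p+dw,z+w)$, and smoothing $w$ approximates this map by contactomorphisms.

\subsection{The order on Legendrians}
A Legendrian isotopy is \emph{non-negative} if $\alpha$ is non-negative on its velocity. For closed Legendrians we write $L_0\preceq L_1$ if there is a non-negative isotopy from $L_0$ to $L_1$. This relation is transitive, and it is preserved by contactomorphisms that preserve the co-orientation. For compactly supported functions $G$ and $H$,
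\begin{equation}\label{eq:compare}
G\le H\quad\Longrightarrow\quad\phi_G^1(L)\preceq\phi_H^1(L),
\end{equation}
because the isotopy $\phi_G^{1-t}\phi_H^t(L)$ has velocity $(\phi_G^{1-t})_*(X_H-X_G)$.

The only rigidity result used in the proof of Theorem \ref{thm:main} is the following.

\begin{lemma}[Chernov--Nemirovski \cite{CN}, Colin--Ferrand--Pushkar \cite{CFP}]\label{lem:order}
Let $u\colon S^n\to\bR$ be smooth and let $L\preceq j^1u$ in $J^1S^n$. Then $\min_Lz\le\min u$.
\end{lemma}
\begin{proof}
By Chekanov's theorem \cite{Chekanov}, the isotopy has a family $F_t$ of generating functions quadratic at infinity, where $F_1$ is a stabilization of $u$. Let $c_-(F_t)$ be the minimax critical value associated with the class of a point. It is non-decreasing along a non-negative isotopy \cite[Section 5]{CN}, and $c_-(F_1)=\min u$. Being a critical value, $c_-(F_0)$ is the $z$-coordinate of a point of $L$.
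\end{proof}

\subsection{Involutivity of \texorpdfstring{$C^0$}{C0}-Legendrians}
Let $\Lambda_0\subseteq J^1S^n$ be the zero section. Every $C^0$-Legendrian is locally of the form considered in the next proposition.

\begin{proposition}\label{prop:key}
Let $U\subseteq J^1S^n$ be open and connected. Let $\varphi\colon U\to U'\subseteq Y'$ be a homeomorphism onto an open set which is a uniform limit of contact embeddings $\varphi_k\colon U\to Y'$, and put $Z=\varphi(\Lambda_0\cap U)$. Let $G_j$ be smooth functions, supported in a fixed compact subset of $U'$, that converge uniformly to $0$. Then every neighborhood of a point of $Z$ meets $\phi^1_{G_j}(Z)$ for all large $j$.
\end{proposition}
\begin{proof}
After passing to a subsequence, and precomposing with $(x,p,z)\mapsto(x,-p,-z)$ if necessary, we may assume that the $\varphi_k$ preserve the co-orientation. For a compactly supported contactomorphism $f$ of $U'$ put
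\[
f^{[k]}=\varphi_k^{-1}f\varphi_k,\qquad f^{[\infty]}=\varphi^{-1}f\varphi,
\]
extended by the identity to $J^1S^n$. By Lemma \ref{lem:inverse}, $f^{[k]}$ is a compactly supported contactomorphism for large $k$, and $f^{[k]}\to f^{[\infty]}$ uniformly. Conjugation by $\varphi_k$ preserves inequalities between Hamiltonians, since it pulls them back and multiplies them by a positive function.

Put $g_j=\phi^1_{G_j}$ and $\epsilon_j=\sup|G_j|$. Suppose, after passing to a subsequence, that some $q\in\Lambda_0\cap U$ has a neighborhood $B'$ of $\varphi(q)$ that is disjoint from every $g_j(Z)$. Choose a compact neighborhood $B\subseteq U$ of $q$ with $\varphi(B)\subseteq\Int B'$. By isotopy extension applied to a small bump function, there is a contactomorphism $f_0$, isotopic to the identity and supported in $B$, such that
\[
f_0(\Lambda_0)=j^1u,\qquad \min u=-c<0.
\]
Let $\rho\ge0$ be compactly supported in $U'$ and equal to $1$ on the supports of all $G_j$, and put $r_t=\phi^t_\rho$.

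As $t\to0$, both $r_t$ and $r_t^{[\infty]}$ converge uniformly to the identity. So we can fix $j$ such that, with $\epsilon=\epsilon_j$ and $g=g_j$, the compact set $(r_{-\epsilon}g)^{[\infty]}(\Lambda_0)$ is disjoint from $B$, and $z>-c$ on $r_{-2\epsilon}^{[\infty]}(\Lambda_0)$. We then fix $k$ so large that the smooth Legendrians
\[
L=(r_{-\epsilon}g)^{[k]}(\Lambda_0),\qquad L_-=r_{-2\epsilon}^{[k]}(\Lambda_0)
\]
have the same two properties: $L\cap B=\varnothing$, and $z>-c$ on $L_-$.

Since $-\epsilon\rho\le G_j\le\epsilon\rho$, \eqref{eq:compare} gives
\[
r^{[k]}_{-\epsilon}(\Lambda_0)\preceq g^{[k]}(\Lambda_0)\preceq r^{[k]}_{\epsilon}(\Lambda_0).
\]
Applying $r^{[k]}_{-\epsilon}$, we get $L_-\preceq L\preceq\Lambda_0$. Now apply $f_0$ to the second relation. It fixes $L$, so
\[
L_-\preceq L=f_0(L)\preceq f_0(\Lambda_0)=j^1u.
\]
Lemma \ref{lem:order} gives $\min_{L_-}z\le-c$, a contradiction.
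\end{proof}

We combine this with the familiar device of truncating a Hamiltonian near its zero set (compare \cite{LS,RZ,Usher}).

\begin{theorem}\label{thm:involutive}
Let $Z$ be a $C^0$-Legendrian, $y\in Z$, and $H$ a $C^1$-function near $y$ that vanishes on $Z$.
\begin{enumerate}
\item In local coordinates, for small $t>0$ there are points $y_t\in Z$ with $y-y_t=tX_H(y)+o(t)$.
\item If $H$ is smooth, then $\phi_H^t(y)\in Z$ for small $|t|$.
\end{enumerate}
\end{theorem}
\begin{proof}
Take a neighborhood $U'$ of $y$ as in Proposition \ref{prop:key}, and replace $Z$ by $Z\cap U'$. Cut off $H$ away from $y$, so that it has compact support in $U'$. Choose smooth functions $H_j$, supported in a fixed compact subset of $U'$, with $H_j\to H$ in $C^1$. If $H$ is smooth, take $H_j=H$.

Fix $t\in\bR$. We have $\sup_Z|H_j|\to0$, and $dH_j(R)$ is uniformly bounded. By \eqref{eq:H} and Gronwall's inequality, there are positive numbers $\epsilon_j\to0$ such that $|H_j|<\epsilon_j$ on $\phi^s_{H_j}(Z)$ for $|s|\le|t|$. Choose smooth functions $\beta_j\colon\bR\to[-2\epsilon_j,2\epsilon_j]$ equal to the identity on $[-\epsilon_j,\epsilon_j]$. Then $G_j=t\,\beta_j\circ H_j$ tends uniformly to $0$, and $\phi^1_{G_j}=\phi^t_{H_j}$ on $Z$. Proposition \ref{prop:key} yields points $y_j\in Z$ with $\phi^t_{H_j}(y_j)\to y$.

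If $H$ is smooth, then $y_j\to\phi_H^{-t}(y)$. As $Z$ is closed in $U'$, this proves (2). In general $X_{H_j}\to X_H$ uniformly. By Arzel\`a--Ascoli, a subsequence of the trajectories through the $y_j$ converges to an integral curve of the continuous vector field $X_H$, which runs in time $t$ from a point $y_t\in Z$ to $y$. This proves (1).
\end{proof}

\section{Coisotropics and Characteristic Foliations}

In this section we deduce Theorem \ref{thm:main} and Corollary \ref{cor:reduction} from Theorem \ref{thm:involutive}.

\subsection{Local models}
Let $C$ be a $C^1$-submanifold with local defining functions $H_1,\dots,H_\kappa$. At a point $y\in C$, the vectors $X_{H_i}(y)$ span $\cD_y$. Hence $C$ is coisotropic at $y$ exactly when
\begin{equation}\label{eq:coiso}
dH_i(X_{H_j})(y)=0\quad\text{for all }i,j.
\end{equation}
This is a closed condition on $y$.

Now let $C$ be smooth and coisotropic. A \emph{characteristic curve} is an integral curve in $C$ of $X_H$, where $H$ is a smooth function vanishing on $C$. Two points lie on the same leaf when they are joined by finitely many characteristic curves. The flows of these vector fields preserve $C$ and $\xi$, so a leaf consists entirely of regular points or entirely of singular points.

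If $\kappa=n+1$, then $C$ is Legendrian, all its points are singular, and the leaves are the components. Otherwise put $m=n-\kappa+1\ge1$. We write $D^l$ for an open ball of dimension $l$.

\begin{lemma}\label{lem:models}
Let $\kappa\le n$.
\begin{enumerate}
\item A regular point has a neighborhood $W\times D^\kappa$ in $C$, with $W\subseteq J^1\bR^{m-1}$ open, on which $\alpha|_C$ is a non-zero multiple of $\pi^*(dz-p\,dx)$. Here $\pi$ is the projection to $W$, and $\cD=\ker d\pi$.
\item A singular point has a neighborhood $S\times D^{\kappa-1}$ in $C$, with $\dim S=2m$, on which $\alpha|_C=\pi^*\lambda$. Here $\pi$ is the projection to $S$ and $d\lambda$ is symplectic. If $v$ is the Liouville vector field, defined by $d\lambda(v,\cdot)=\lambda$, then $\cD=(d\pi)^{-1}(\bR v)$, and the singular points are those lying over zeros of $v$.
\end{enumerate}
In particular, regular points are dense in $C$.
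\end{lemma}
\begin{proof}
All forms are restricted to $C$. The space $\cD$ is the kernel of $d\alpha$ on $TC\cap\xi$. At a regular point, $d\alpha$ has rank $2m-2$ on $TC\cap\xi$. So $\alpha\wedge(d\alpha)^{m-1}\neq0$ at regular points, while $\alpha\wedge(d\alpha)^m=0$ on all of $C$. Pfaff's normal form theorem gives (1).

At a singular point, $d\alpha$ has rank $2m$ on $TC$. Differentiating $\alpha\wedge(d\alpha)^m=0$ gives $(d\alpha)^{m+1}=0$, so the rank equals $2m$ nearby. Thus $\ker d\alpha$ is a foliation of dimension $\kappa-1$. Contracting $\alpha\wedge(d\alpha)^m=0$ with a vector in $\ker d\alpha$ shows that $\alpha$ vanishes on this foliation. Hence $\alpha$ descends to its local leaf space $S$, and (2) follows. Since $d\lambda\neq0$, the zero set of $\lambda$ has empty interior.
\end{proof}

We call these neighborhoods \emph{regular charts} and \emph{singular charts}, and we call the fibers of $\pi$ in a regular chart \emph{plaques}. In a regular chart, the preimage of a Legendrian of $W$ is a Legendrian of $Y$. The point $(x_0,p_0,z_0)$ is the intersection of the Legendrians $\{x=x_0,\ z=z_0\}$ and $\{p=p_0,\ z=z_0+p_0(x-x_0)\}$. Therefore every plaque is the intersection of two Legendrians that are closed subsets of the chart.

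\subsection{Rigidity of coisotropics}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
By the discussion above, a dense set of points of $C$ lie on Legendrians $\Lambda\subseteq C$. Let $y\in\varphi(\Lambda)$, and let $H_i$ be $C^1$ defining functions for $C'$ near $y$. They vanish on the $C^0$-Legendrian $\varphi(\Lambda)\subseteq C'$, so Theorem \ref{thm:involutive}(1) gives $X_{H_j}(y)\in T_yC'$. Thus \eqref{eq:coiso} holds on a dense subset of $C'$, and hence everywhere.
\end{proof}

\subsection{Rigidity of the characteristic foliation}
From now on $C'$ is smooth. It is coisotropic of the same codimension $\kappa$, so the roles of $\varphi$ and $\varphi^{-1}$ are symmetric. Theorem \ref{thm:main}(2) is clear when $\kappa=0$ or $\kappa=n+1$, and we assume $1\le\kappa\le n$.

\begin{lemma}\label{lem:plaques}
Fix a regular chart of $C$.
\begin{enumerate}
\item If a $C^0$-Legendrian $Z\subseteq C$ contains a point $y$ of the chart, then it contains a neighborhood of $y$ in its plaque.
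\item The map $\pi\circ\varphi^{-1}$ is constant along every characteristic curve of $C'$ lying in the image of the chart.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that a $C^0$-Legendrian is a closed subset of an open part of a coisotropic. By Theorem \ref{thm:involutive}(2), the set of times at which a characteristic curve in that part lies on the $C^0$-Legendrian is open. It is also closed. So the curve either misses the $C^0$-Legendrian or lies on it.

Part (1) follows because the compositions $\phi_{H_1}^{t_1}\cdots\phi_{H_\kappa}^{t_\kappa}(y)$ sweep out a neighborhood of $y$ in its plaque. For (2), apply the same statement to the images of the two Legendrians whose intersection is a given plaque.
\end{proof}

We need one fact about a zero $a$ of the Liouville field $v$. Since $L_vd\lambda=d\lambda$, the matrix $Dv(a)-\frac12\id$ is infinitesimally symplectic. So the eigenvalues of $Dv(a)$ are symmetric under $\mu\mapsto1-\mu$, and at least $m$ of them have positive real part. The local unstable manifold $W^u$ of $a$ therefore satisfies
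\begin{equation}\label{eq:unstable}
\dim W^u\ge m\ge1.
\end{equation}
Every point of $W^u$ converges to $a$ under the backward flow.

\begin{proposition}\label{prop:regular}
The map $\varphi$ sends regular points to regular points and singular points to singular points.
\end{proposition}
\begin{proof}
By symmetry, it suffices to exclude that $y\in C$ is regular while $y'=\varphi(y)$ is singular. Take a regular chart at $y$, and a singular chart $S\times D^{\kappa-1}$ at $y'=(a,0)$ inside its image. Let $F\subseteq C'$ be the image of the plaque through $y$. It is a topological manifold of dimension $\kappa$.

By Lemmas \ref{lem:models}(2) and \ref{lem:plaques}(2), the continuous map $\pi\circ\varphi^{-1}$ is constant on the product of each orbit of $v$ with $D^{\kappa-1}$. Hence
\[
W^u\times D^{\kappa-1}\subseteq F.
\]
Invariance of domain gives $\dim W^u\le1$, so $m=1$ and $\kappa=n$ by \eqref{eq:unstable}. The linearization $Dv(a)$ then has one positive and one non-positive eigenvalue. By the stable or the center manifold theorem, there is a $C^1$-curve $\Gamma\subseteq S$ through $a$, transverse to $W^u$, to which $v$ is everywhere tangent. The form $\lambda=d\lambda(v,\cdot)$ vanishes on $\Gamma$. Thus $\Gamma\times D^{n-1}$ is a Legendrian of class $C^1$.

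Its preimage under $\varphi$ is a $C^0$-Legendrian in $C$ through $y$. By Lemma \ref{lem:plaques}(1), $\Gamma\times D^{n-1}$ contains a neighborhood of $y'$ in $F$. So $\Gamma$ contains a neighborhood of $a$ in $W^u$, which contradicts transversality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Let $y\in C$ and let $H$ be a smooth function vanishing on $C'$ near $\varphi(y)$. Consider the continuous local flow $\gamma_t=\varphi^{-1}\phi_H^t\varphi$ on $C$. By Proposition \ref{prop:regular}, it preserves both the regular and the singular set. We claim that $\gamma_t(y)$ lies on the leaf of $y$ for small $|t|$. Given the claim, $\varphi^{-1}$ maps leaves into leaves. By symmetry so does $\varphi$, and the theorem follows.

For regular $y$, the claim is Lemma \ref{lem:plaques}(2). Let $y=(a,0)$ in a singular chart $S\times D^{\kappa-1}$. By \eqref{eq:unstable} we can choose $b\in W^u\setminus\{a\}$. Let $\ell$ be the backward orbit of $b$, including $b$, so that $\ol\ell=\ell\cup\{a\}$. Choose $t_0>0$ and a neighborhood $N$ of $y$ in $C$ such that
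\[
\gamma_t(N)\subseteq(S\setminus\{b\})\times D^{\kappa-1}\qquad\text{for }|t|\le t_0.
\]

Let $y_1\in N\cap(\ell\times D^{\kappa-1})$, and consider the set of $t\in[-t_0,t_0]$ with $\gamma_t(y_1)\in\ell\times D^{\kappa-1}$. It is closed, because $\gamma_t(y_1)$ is always regular. It is open by Lemma \ref{lem:plaques}(2), because $(\ell\setminus\{b\})\times D^{\kappa-1}$ is an integral manifold of $\cD$ and so contains a small plaque around each of its points. Hence it is all of $[-t_0,t_0]$.

Letting $y_1\to y$, we get $\gamma_t(y)\in\ol\ell\times D^{\kappa-1}$. This point is singular, so it lies in $\{a\}\times D^{\kappa-1}$, which is contained in the leaf of $y$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:reduction}]
By Proposition \ref{prop:regular} and Lemma \ref{lem:plaques}(2), applied to $\varphi$ and to $\varphi^{-1}$, there is a homeomorphism $\ol\varphi$ of local leaf spaces with $\pi'\varphi=\ol\varphi\pi$ near the given point. Suppose it is a $C^1$-diffeomorphism, and let $\ell$ be a Legendrian in the first leaf space. The image of the Legendrian $\pi^{-1}(\ell)$ is locally the $C^1$-submanifold $(\pi')^{-1}(\ol\varphi(\ell))$, which is Legendrian by Theorem \ref{thm:main}(1). So $\ol\varphi(\ell)$ is Legendrian. Every vector in the contact structure is tangent to some $\ell$, and the corollary follows.
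\end{proof}

\section{Loose Legendrians}

In this section $n\ge2$, and we prove Theorem \ref{thm:loose}.

\subsection{Stabilizing a neighborhood}
A \emph{formal Legendrian isotopy} between Legendrian embeddings $f_0$ and $f_1$ is a smooth isotopy $f_t$ covered by bundle monomorphisms $F_t^s$, $s,t\in[0,1]$. One requires that $F_t^0=df_t$, that $F_t^1$ has Lagrangian image in the contact structure, and that $F_t^s=df_t$ for $t=0,1$.

\begin{theorem}[Murphy \cite{Murphy}; see {\cite[Section 2]{EM}}]\label{thm:murphy}
In a contact manifold of dimension at least $5$, the following hold.
\begin{enumerate}
\item Every Legendrian embedding of a connected manifold is formally Legendrian isotopic to a loose one, by a formal isotopy supported in an arbitrarily small neighborhood of a given point.
\item If two loose Legendrian embeddings of a connected manifold are joined by a compactly supported formal Legendrian isotopy, then they are joined by a compactly supported Legendrian isotopy.
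\end{enumerate}
\end{theorem}

We need to carry a neighborhood along in (1).

\begin{lemma}\label{lem:thicken}
Let $\Lambda'\subseteq Y'$ be a properly embedded Legendrian and $B'$ an open Darboux ball meeting it in a disk. There are a smooth isotopy $e_t$ of $Y'$, compactly supported in $B'$ and with $e_0=\id$, a neighborhood $N'$ of $\Lambda'$, and bundle isomorphisms $E_t^s\colon TY'|_{N'}\to TY'$ covering $e_t$, such that:
\begin{enumerate}
\item $E_t^0=de_t$, and $E_t^1$ preserves $\xi'$ with its conformal symplectic structure;
\item $E_t^s=de_t$ for $t=0,1$, and also outside a compact subset of $B'$; in particular $e_1$ is contact on $N'$;
\item $e_1(\Lambda')$ has a loose chart in $B'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Theorem \ref{thm:murphy}(1) inside $B'$ to get $(f_t,F_t^s)$, with $f_0$ the inclusion. By the Legendrian neighborhood theorem, $f_1$ extends to a contact embedding $e_1$ of a neighborhood of $\Lambda'$, equal to the inclusion outside a compact subset of $B'$. All further choices are made relative to $t=0,1$ and to the complement of such a subset.

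Along $\Lambda'$, the extensions of $F_t^1$ to an isomorphism $E_t^1$ as in (1) form a contractible space, so we can choose one. Restriction from isomorphisms of $TY'$ to monomorphisms of $T\Lambda'$ is a fibration, so the homotopy $F_t^s$ lifts to $E_t^s$. The isomorphisms $E_t^0$ extend $df_t$. By the tubular neighborhood theorem they are the derivatives along $\Lambda'$ of embeddings $e_t$ of a neighborhood. Finally, extend $E_t^s$ to a thin neighborhood $N'$ by retracting it onto $\Lambda'$, and extend $e_t$ to $Y'$ by isotopy extension.
\end{proof}

\subsection{Invariance of looseness}

\begin{proof}[Proof of Theorem \ref{thm:loose}]
The image $\Lambda'=\varphi(\Lambda)$ is properly embedded, and it is Legendrian by Theorem \ref{thm:main}. By symmetry, it suffices to take a loose chart $U$ for a component of $\Lambda$ and to find one for the corresponding component of $\Lambda'$.

After shrinking $U$ slightly, we may assume that $\ol U$ is compact and that there are closed $n$-disks $K\subseteq\Int K_+\subseteq\Lambda$ with $\ol U\cap\Lambda\subseteq\Int K$. Pick $q\in\Int K\setminus\ol U$. Choose a Darboux ball $B'$ at $\varphi(q)$ so small that
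\[
\ol{B'}\cap\varphi(\ol U)=\varnothing,\qquad \ol{B'}\cap\Lambda'\subseteq\varphi(\Int K),
\]
and take $e_t$, $E_t^s$, $N'$ from Lemma \ref{lem:thicken}. We will show that the inclusion of $\Lambda'$ is joined to $e_1|_{\Lambda'}$ by a compactly supported Legendrian isotopy. By Lemma \ref{lem:thicken}(3) and isotopy extension, this proves the theorem.

\emph{Step 1: choice of an approximation.}
In a standard neighborhood of $\Lambda$, let $V=\{x\in K_+,\ |p|\le r,\ |z|\le r\}$, and let $V^c$ be the part of $V$ over $K_+\setminus\Int K$. Take $r$ so small that $V\cap\Lambda=K_+$, $\varphi(V)\subseteq N'$, and $V^c$ is disjoint from $\ol U\cup\varphi^{-1}(\ol{B'})$. Let $\psi$ be a contact embedding of a neighborhood of $V\cup\ol U$ that is uniformly close to $\varphi$. Put
\[
P=V\cap\psi^{-1}(\Lambda'),\qquad A=\psi(V^c)\cup\bigl(\Lambda'\setminus\psi(\Int V)\bigr).
\]
By compactness and Lemma \ref{lem:inverse}, if $\psi$ is close enough to $\varphi$, then $\psi(V)\subseteq N'$, the set $P$ is as close to the zero section as we like, and the closed sets $A$, $\psi(\ol U)$, $\ol{B'}$ are pairwise disjoint.

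\emph{Step 2: the $h$-principle.}
The restrictions of $\psi$ and $e_1\psi$ to $\Int K$ are proper Legendrian embeddings into $Y'\setminus A$. Both have the loose chart $\psi(U)$, because $e_1$ is supported in $B'$. They are joined by the compactly supported formal Legendrian isotopy $(e_t\psi,\ E_t^s\circ d\psi)$. By Theorem \ref{thm:murphy}(2) and isotopy extension, there is a contact isotopy, compactly supported in $Y'\setminus A$, whose time-one map $\Theta$ satisfies $\Theta\psi=e_1\psi$ on $K$.

The germ $(e_1\psi)^{-1}\Theta\psi$ along $K$ fixes $K$ pointwise, and it is the identity near $\partial K$. Such a germ is isotopic to the identity through germs with the same properties. Indeed, conjugation by the dilations $(x,tp,tz)$ deforms it, as $t\to0$, to a map
\begin{equation}\label{eq:scaling}
(x,p,z)\longmapsto(x,\ \mu p+z\,d\mu,\ \mu z),\qquad\mu=\mu(x)>0,
\end{equation}
and $\mu$ can be deformed linearly to $1$. We cut off this isotopy and use it to correct $\Theta$. We obtain
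\begin{equation}\label{eq:theta}
\Theta=e_1\quad\text{on }A\text{ and on a neighborhood of }\psi(K).
\end{equation}

\emph{Step 3: pushing $\Lambda'$ into that neighborhood.}
Fix $\chi\colon K_+\to[0,1]$ equal to $1$ on $K$ and to $0$ near $\partial K_+$. For $\sigma\in[0,1)$, let $\delta_\sigma$ be the contactomorphism \eqref{eq:scaling} with $\mu=1-\sigma\chi$. These maps are bounded on the fibers uniformly in $\sigma$. So if $P$ was taken close enough to the zero section, all the sets $\delta_\sigma(P)$ lie in $\{|p|<r,\ |z|<r\}$. Then
\[
\Lambda'_\sigma=\psi(\delta_\sigma(P))\cup\bigl(\Lambda'\setminus\psi(V)\bigr)
\]
is a compactly supported Legendrian isotopy in $N'$ that starts at $\Lambda'$.

Over $K$, the map $\delta_\sigma$ scales the fibers by $1-\sigma$. The rest of $\Lambda'_\sigma$ lies in $A$. Hence, for $\sigma$ close to $1$, \eqref{eq:theta} shows that $\Theta=e_1$ on $\Lambda'_\sigma$. Since $e_1$ is contact on $N'$, we have Legendrian isotopies
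\[
\Lambda'\ \sim\ \Lambda'_\sigma\ \sim\ \Theta(\Lambda'_\sigma)=e_1(\Lambda'_\sigma)\ \sim\ e_1(\Lambda'),
\]
all compactly supported, as required.
\end{proof}

\section{Gauss Maps and Twisted Generating Functions}

In this section we prove Theorem \ref{thm:gauss} and Corollary \ref{cor:gauss}. We write $T_c$ for translation by $c$ in the $z$-direction, and $\pi$ for the projection of a one-jet space to its base.

\subsection{Twisted generating functions}
We recall what we need from Abouzaid--Courte--Guillermou--Kragh \cite{ACGK}. A generating function is \emph{linear at infinity} if it has the form
\[
f(x,w,v)=w+f_0(x,v)+\varepsilon(x,w,v),\qquad(w,v)\in\bR\times\bR^l,
\]
where the support of $\varepsilon$ is proper over the base. Let $q$ be a family of quadratic forms with eigenvalues $\pm1$ in new variables $u$. The stabilization of $f$ by $q$ is
\[
f\oplus_bq=w+f_0+q(u)+\chi(u)\,\varepsilon.
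\]
Here $\chi$ is a cut-off function, equal to $1$ near $u=0$, whose scale $b$ is so large that $|\varepsilon\,d_u\chi|<|d_uq|$ for $u\ne0$.

In this paper, a \emph{twisted generating function} over a closed manifold $N$ is always linear at infinity. It consists of an ordered open cover $(N_i)$, generating functions $f_i$ over $N_i$, and families $q_{ij}$ over $N_i\cap N_j$ for $i<j$, such that
\[
f_i\oplus_bq_{ij}=f_j,\qquad q_{ij}\oplus q_{jl}=q_{il}.
\]
Together the $f_i$ generate a Legendrian in $J^1N$. The cocycle $(q_{ij})$ defines a homotopy class $h\colon N\to U/O$, called the \emph{twisting}.

\begin{theorem}[{\cite[Sections 2--4]{ACGK}}]\label{thm:acgk}
Let $N$ be a closed connected manifold.
\begin{enumerate}
\item (Doubling.) Let $L\subseteq J^1N$ be a closed Legendrian whose Gauss map is homotopic to $h\circ\pi$. For small $t>0$, the link $L\cup T_tL$ has a twisted generating function with twisting $h$.
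\item (Homotopy lifting.) For closed Legendrians in $J^1N$, the existence of a twisted generating function with twisting $h$ is invariant under Legendrian isotopy.
\item (Tubes.) Let $(f_i,q_{ij})$ have twisting $h$. Suppose that $c$ is a regular value of every $f_i(x,\cdot)$, and that each $\{f_i(x,\cdot)\le c\}$ has reduced integral cohomology $\bZ$, concentrated in one degree. Then $h$ vanishes on homotopy groups and $J\circ h$ is null-homotopic.
\end{enumerate}
\end{theorem}

Part (3) combines two steps of \cite{ACGK}. Such a function is of tube type after stabilization, and the twisting of a function of tube type is constrained by the $J$-homomorphism and by B\"okstedt's theorem on the space of tubes.

\subsection{Separating the double}
Let $M$ be a closed connected Riemannian manifold, and put $V_r=\{|p|\le r,\ |z|\le r\}\subseteq J^1M$.

\begin{lemma}\label{lem:separate}
Let $\epsilon=r/200$, and let $L\subseteq V_\epsilon$ and $L_+\subseteq J^1M\setminus V_{2r}$ be closed Legendrians. Suppose that $L\cup L_+$ is Legendrian isotopic to $L\cup T_tL$ for small $t>0$, and that the Gauss map of $L$ is homotopic to $h\circ\pi$. Then there is a twisted generating function over $M$, with twisting $h$, whose Legendrian meets $\{z\le5\epsilon\}$ exactly in $L$.
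\end{lemma}
\begin{proof}
Let $S^1=\bR/10\bZ$, with coordinates $(u,\nu,\zeta)$ on $J^1S^1$. For Legendrians $L_1\subseteq J^1M$ and $\gamma\subseteq J^1S^1$, let $L_1\boxplus\gamma\subseteq J^1(M\times S^1)$ be their product, with height $z+\zeta$. Put $a=10\epsilon$, and choose $\theta\colon S^1\to[-r,r]$ with $\theta(u)=a-2au$ on $[-1,3]$. Let $\gamma_0$ be the zero section and $\gamma_1=j^1\theta$.

By Theorem \ref{thm:acgk}(1) and (2), the link $(L\cup L_+)\boxplus\gamma_0$ has a twisted generating function whose twisting is the pull-back of $h$. For $t\in[0,1]$, the Legendrian $L\boxplus j^1(t\theta)$ is disjoint from $L_+\boxplus\gamma_0$, because $T_cL\subseteq V_{2r}$ for $|c|\le r$. Hence
\begin{equation}\label{eq:link}
(L\boxplus\gamma_1)\cup(L_+\boxplus\gamma_0)
\end{equation}
also has such a function.

Take a large number $A$, and consider the embedded polygonal curve $\Gamma\subseteq T^*S^1$ with successive vertices
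\[
(0,-\infty),\quad(0,-a),\quad(1,-a),\quad(1,-A),\quad(2,-A),\quad(2,+\infty).
\]
On its three vertical sides, a primitive $\zeta_\Gamma$ of $\nu\,du$ takes the values $0$, $-a$ and $-a-A$. The curve $\Gamma$ meets the projection of $\gamma_1$ at $u=0,1,2$, where $\theta-\zeta_\Gamma$ equals $a$, $0$ and $A-2a$. It meets the projection of $\gamma_0$ only at $u=2$, where $-\zeta_\Gamma=A+a$. All four intersections are transverse.

Round the corners without changing these values. Then modify $\Gamma$ where $\nu$ is large, so that it returns to the fiber $\{u=0\}$ and $\int_\Gamma\nu\,du=0$. Now a compactly supported Hamiltonian isotopy of $T^*S^1$ takes $\Gamma$ to that fiber. Its contact lift acts on $J^1S^1$ and on $J^1(M\times S^1)$, compatibly with $\boxplus$. It sends a point of height $\zeta$ over $\Gamma$ to a point of height $\zeta-\zeta_\Gamma$ over the fiber.

Apply this isotopy to \eqref{eq:link}, use Theorem \ref{thm:acgk}(2), and restrict the resulting function to $M\times\{0\}$. By transversality, the restriction is a twisted generating function. It has twisting $h$ and generates
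\[
T_aL\ \cup\ L\ \cup\ T_{A-2a}L\ \cup\ T_{A+a}L_+.
\]
For large $A$, only $L$ meets $\{z\le5\epsilon\}$.
\end{proof}

\subsection{The cohomology of the sublevel sets}
We work in the derived $\infty$-category of sheaves of abelian groups. We identify $J^1M_0$ with $\{\tau>0\}\subseteq S^*(M_0\times\bR)$, where $\tau$ is dual to $z$, and write $\SSi$ for the singular support at infinity \cite{KS}. A sheaf is \emph{simple} along a Legendrian if its microstalks are shifts of $\bZ$.

\begin{lemma}\label{lem:sheaf}
Let $(f_i,q_{ij})$ be as in Lemma \ref{lem:separate}, and let $M_0\subseteq M$ be an open ball. There is a sheaf $\cF$ on $M_0\times\bR$ with $\SSi(\cF)\subseteq L$ that is simple along $L$ and vanishes for $z<-\epsilon$. For $z>\epsilon$ it is constant, and its stalk $E$ is a shift of the reduced cochain complex of $\{f_i(x,\cdot)\le5\epsilon\}$.
\end{lemma}
\begin{proof}
For a function $f$ linear at infinity, put $\Gamma_f=\{f\le z\}$ and $\cF_f=\rho_!\bZ_{\Gamma_f}$, where $\rho$ forgets the fiber variables. After a shear, each sublevel set of $f(x,\cdot)$ is a half-space outside a compact set. So its compactly supported cohomology, which is the stalk of $\cF_f$, is its reduced cohomology. By Morse theory, $\cF_f$ is simple along the Legendrian generated by $f$ and has no other singular support at infinity.

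Let $Q$ be the negative eigenbundle of a family $q$. The bound on $\varepsilon\,d_u\chi$ gives $f\oplus_bq\le f$ on $Q$, so $\Gamma_f\times Q$ is a closed subset of $\Gamma_{f\oplus_bq}$. Restriction defines a morphism
\[
\cF_{f\oplus_bq}\longrightarrow\cF_f\otimes\ell_q,
\]
where $\ell_q$, the fiberwise compactly supported cohomology of $Q$, is a shifted local system of rank one. Fix the old variables. As a function of $u$, $f\oplus_bq$ then has a single critical point, with value $f$, and it is joined linearly to $f+q$ through functions with the same property. So the sublevel set has the compactly supported cohomology of $Q$ when $z\ge f$, and none when $z<f$. By base change, the morphism is an isomorphism.

These isomorphisms come from inclusions of spaces that are strictly associative for direct sums of quadratic forms. Hence the $\cF_{f_i}$ form a descent datum twisted by the cocycle $(\ell_{q_{ij}})$. This cocycle is classified by elements of $H^1(M;\bZ)$ and $H^2(M;\bZ/2)$, so it is trivial over $M_0$. Thus shifts of the $\cF_{f_i}$ glue over $M_0$. Restrict the result to $\{z<5\epsilon\}$, and extend it constantly upward.
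\end{proof}

\begin{lemma}\label{lem:rank}
In the situation of Lemma \ref{lem:sheaf}, suppose that $\cG$ is a compactly supported sheaf on $M_0\times\bR$ such that $\SSi(\cG)\cap V_{2r}=\varnothing$ and $\Hom(\cG,\cF)$ is a shift of $\bZ$. Then $E$ is a shift of $\bZ$.
\end{lemma}
\begin{proof}
Let $\cE=\cF_{\{z<2\epsilon\}}$, so that there is a fiber sequence
\[
\cE\longrightarrow\cF\longrightarrow E\otimes\bZ_{\{z\ge2\epsilon\}}.
\]
The sheaf $\cE$ is supported in $\{|z|\le2\epsilon\}$, and $\SSi(\cE)\subseteq V_{2\epsilon}$. For $0\le t\le5\epsilon$, the sheaves $\cG$ and $T_t\cE$ have disjoint singular supports at infinity. By non-characteristic deformation (\cite[Section 5.4]{KS}, \cite[Proposition 3.18]{Kuo}), the continuation morphism $\cE\to T_{5\epsilon}\cE$ induces an isomorphism on $\Hom(\cG,-)$. This morphism is zero, because the two sheaves have disjoint supports. Hence $\Hom(\cG,\cE)=0$. As $E$ is a perfect complex,
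\[
\Hom(\cG,\cF)\simeq E\otimes\Hom(\cG,\bZ_{\{z\ge2\epsilon\}}).
\]
So $E$ is invertible in the derived category of $\bZ$, and therefore is a shift of $\bZ$.
\end{proof}

\subsection{Invariance of the Gauss map}
The test sheaf $\cG$ will be the image of a lens, in the sense of \cite{GV}, whose size is fixed before $k$ is chosen.

\begin{proof}[Proof of Theorem \ref{thm:gauss}]
Put $M=\Lambda'$, and identify a neighborhood of it with a neighborhood of the zero section of $J^1M$. We may assume that the $\varphi_k$ preserve the co-orientation near $\Lambda$. Otherwise we reverse the co-orientation of $Y$ and treat the two subsequences separately.

We first make choices that do not depend on $k$. Let $\Lambda_+$ be a small Reeb push-off of $\Lambda$. Let $M_0\cong\bR^n$ be an open ball in $M$. Let $B$ be a small closed Darboux ball, identified with a round ball in $J^1\bR^n$ so that $\Lambda\cap B$ is the zero section, such that $\varphi(B)\subseteq J^1M_0$. Let $\beta\colon\bR^n\to[0,1]$ be a bump function with small support whose only critical point in $\{\beta>0\}$ is a non-degenerate maximum with value $1$. For small $c>0$, put
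\[
u_t=c-2ct\beta,\qquad\Sigma=\{u_1(x)\le z<u_0(x)\}\subseteq\bR^n\times\bR.
\]
Over the support of $\beta$, the Legendrians $j^1u_t$, $t\in[0,1]$, lie in $\Int B$. They cross the zero section exactly once, at $t=1/2$, and they do so transversely. The set $S=\SSi(\bZ_\Sigma)$ lies in $j^1u_0\cup j^1u_1$, so it is a compact subset of $B\setminus\Lambda$.

The compact set $\varphi(\Lambda_+\cup S)$ is disjoint from $M$. So there is $r>0$ such that, for all large $k$,
\[
\varphi_k(\Lambda_+\cup S)\cap V_{2r}=\varnothing,\qquad L:=\varphi_k(\Lambda)\subseteq V_{r/200},\qquad\varphi_k(B)\subseteq J^1M_0.
\]
For large $k$, the map $\pi\varphi_k|_\Lambda$ is also homotopic to the homeomorphism $\varphi|_\Lambda$. So $\pi|_L$ is a homotopy equivalence, and $g\simeq h\circ\pi$ for some $h\colon M\to U/O$.

Put $L_+=\varphi_k(\Lambda_+)$. Moving $\Lambda_+$ back toward $\Lambda$ turns $L_+$ into the $1$-jet of a small positive function in a standard neighborhood of $L$. For small $t>0$, $T_tL$ is also such a $1$-jet. So $L\cup L_+$ is Legendrian isotopic to $L\cup T_tL$. Lemmas \ref{lem:separate} and \ref{lem:sheaf} now give $(f_i,q_{ij})$ and $\cF$.

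By the contact disk theorem \cite[Theorem 2.6.7]{Geiges}, $\varphi_k|_B$ extends to the time-one map $\psi$ of a compactly supported contact isotopy of $J^1\bR^n=J^1M_0$. Its quantization \cite{GKS} is an autoequivalence $\Psi$ of the category of sheaves on $M_0\times\bR$. It preserves compactness of supports, moves $\SSi$ by $\psi$, and preserves simple sheaves \cite[Theorem 7.5.11]{KS}.

Put $\cG=\Psi\bZ_\Sigma$. Then $\SSi(\cG)=\varphi_k(S)$ is disjoint from $V_{2r}$. Inside $B$, the sheaf $\Psi^{-1}\cF$ has singular support the zero section, and it is simple there. Apply the microlocal Morse lemma to the open sets $\{z<u_t\}$. There is exactly one transverse crossing, so
\[
\Hom(\cG,\cF)\simeq\Hom(\bZ_\Sigma,\Psi^{-1}\cF)
\]
is a microstalk of $\Psi^{-1}\cF$, that is, a shift of $\bZ$. By Lemma \ref{lem:rank}, so is $E$.

The level $5\epsilon$ is regular for every $f_i(x,\cdot)$, and $M$ is connected. So all the sublevel sets $\{f_i(x,\cdot)\le5\epsilon\}$ have reduced cohomology $\bZ$ in one degree. Theorem \ref{thm:acgk}(3) applies to $h$, and the theorem follows.
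\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gauss}]
Since $\varphi_k\in\operatorname{Cont}_0(Y,\xi)$, the embedding $\varphi_k|_\Lambda$ has Gauss map $g_\Lambda$ with respect to the fixed Lagrangian subbundle. On a standard neighborhood of $\Lambda'$, that subbundle differs from the vertical one by the class $g_{\Lambda'}\circ\pi$. As $\pi\varphi_k|_\Lambda\simeq\varphi|_\Lambda$, we get
\[
g_\Lambda-g_{\Lambda'}\circ\varphi=g\circ\varphi_k\qquad\text{in the group }[\Lambda,U/O].
\]
Since $J$ is additive, Theorem \ref{thm:gauss} gives the assertions about homotopy groups, about $J$, and about homotopy spheres. Finally, $J$ is an isomorphism on $\pi_1$, $\pi_2$ and $\pi_3$, and $\pi_4(U/O)=0$. So a map from a complex of dimension at most $4$ to $U/O$ is null-homotopic as soon as its composition with $J$ is.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACGK} M. Abouzaid, S. Courte, S. Guillermou and T. Kragh, \emph{Twisted generating functions and the nearby Lagrangian conjecture}, Duke Math. J. 174 (2025), 949--1011.

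\bibitem{AIKL} T. Asano, Y. Ike, C. Kuo and W. Li, \emph{$C^0$-rigidity of Legendrians and coisotropics via sheaf quantization}, arXiv:2510.01746.

\bibitem{Chekanov} Yu. V. Chekanov, \emph{Critical points of quasi-functions and generating families of Legendrian manifolds}, Funct. Anal. Appl. 30 (1996), 118--128.

\bibitem{CN} V. Chernov and S. Nemirovski, \emph{Legendrian links, causality, and the Low conjecture}, Geom. Funct. Anal. 19 (2010), 1320--1333.

\bibitem{CFP} V. Colin, E. Ferrand and P. Pushkar, \emph{Positive isotopies of Legendrian submanifolds and applications}, Int. Math. Res. Not. (2017), 6231--6254.

\bibitem{DRSknot} G. Dimitroglou Rizell and M. G. Sullivan, \emph{$C^0$-limits of Legendrian knots and contact non-squeezing}, arXiv:2201.04579.

\bibitem{DRS} G. Dimitroglou Rizell and M. G. Sullivan, \emph{$C^0$-limits of Legendrians and positive loops}, arXiv:2212.09190.

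\bibitem{EM} Y. Eliashberg and E. Murphy, \emph{Lagrangian caps}, Geom. Funct. Anal. 23 (2013), 1483--1514.

\bibitem{Geiges} H. Geiges, \emph{An Introduction to Contact Topology}, Cambridge University Press, 2008.

\bibitem{Gui} S. Guillermou, \emph{Sheaves and symplectic geometry of cotangent bundles}, Ast\'erisque 440 (2023).

\bibitem{GKS} S. Guillermou, M. Kashiwara and P. Schapira, \emph{Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems}, Duke Math. J. 161 (2012), 201--245.

\bibitem{GV} S. Guillermou and C. Viterbo, \emph{The singular support of sheaves is $\gamma$-coisotropic}, Geom. Funct. Anal. 34 (2024).

\bibitem{HLS} V. Humili\`ere, R. Leclercq and S. Seyfaddini, \emph{Coisotropic rigidity and $C^0$-symplectic geometry}, Duke Math. J. 164 (2015), 767--799.

\bibitem{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on Manifolds}, Springer, 1990.

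\bibitem{Kuo} C. Kuo, \emph{Wrapped sheaves}, Adv. Math. 415 (2023).

\bibitem{LS} F. Laudenbach and J.-C. Sikorav, \emph{Hamiltonian disjunction and limits of Lagrangian submanifolds}, Int. Math. Res. Not. (1994), 161--168.

\bibitem{MS} S. M\"uller and P. Spaeth, \emph{Gromov's alternative, Eliashberg's shape invariant, and $C^0$-rigidity of contact diffeomorphisms}, Internat. J. Math. 25 (2014).

\bibitem{Murphy} E. Murphy, \emph{Loose Legendrian embeddings in high dimensional contact manifolds}, arXiv:1201.2245.

\bibitem{RZ} D. Rosen and J. Zhang, \emph{Chekanov's dichotomy in contact topology}, arXiv:1808.08459.

\bibitem{SS} B. Serraille and M. Stoki\'c, \emph{$C^0$-contact geometry of surfaces in $3$-manifolds}, arXiv:2509.02430.

\bibitem{Stokic22} M. Stoki\'c, \emph{New steps in $C^0$ symplectic and contact geometry of smooth submanifolds}, arXiv:2202.07996.

\bibitem{Stokic24} M. Stoki\'c, \emph{$C^0$-flexibility of Legendrian discs in $\bR^5$}, arXiv:2406.04194.

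\bibitem{Usher} M. Usher, \emph{Local rigidity, contact homeomorphisms, and conformal factors}, arXiv:2001.08729.

\end{thebibliography}

\end{document}
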